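# Beyond-mean-field shift of the collective frequencies of a trapped Bose gas from the many-body Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exact linear response of $N$ harmonically trapped bosons contains the Lee-Huang-Yang shift of the compressional frequencies. The proof covers a class of soft repulsive potentials, at weak coupling and large $N$. It assumes neither hydrodynamics nor the validity of perturbation theory. On average over the trap frequencies, the strength function is determined with an error smaller than the shift, for any ratio of the range of the force to the healing length. The formula of Pitaevskii and Stringari is the short-range limit of the result, and is an upper bound to the shift for these potentials. Spherical, axial and triaxial traps are treated.

---

The compressional oscillations of a trapped superfluid are a precise probe of its equation of state. In mean field theory a large condensate in a spherical trap of frequency $\omega$ breathes at $\omega_M=\sqrt5\,\omega$ [1]. Pitaevskii and Stringari [2], and Braaten and Pearson [3], predicted the quantum correction
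$$\frac{\delta\omega_M}{\omega_M}=\frac{63\sqrt\pi}{128}\sqrt{a^3n(0)},\tag{1}$$
where $a$ is the scattering length and $n(0)$ the central density. An upward shift of this kind was later seen in a condensate of fermion pairs [4].

Equation (1) was obtained in [2] by inserting the Lee-Huang-Yang (LHY) equation of state [5] into superfluid hydrodynamics. Higher-order and finite-range terms have been added in the same way [6,7]. Giorgini recovered the hydrodynamic equations from a time-dependent mean field scheme [8]. Dereziński and Pettinari recently computed the first perturbative correction to the sound velocity for general weak potentials [9]. None of these treatments bounds the difference from the exact response.

Rigorous results exist for the LHY energy, first for soft potentials [10] and then in general [11]. Excitation spectra of trapped gases are controlled in the mean field and Gross-Pitaevskii limits [12,13], where the cloud spans a bounded number of healing lengths. The Euler equations have been derived with the mean field pressure [14]. To our knowledge, no proof of (1) from the many-body Hamiltonian has been given for any interaction. Here we give one in the regime of soft potentials. The general result is Eq. (28) below.

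We set $\hbar=m=1$, take the range of the force as the unit of length, and start from
$$H=\sum_{i=1}^N\Big(-\tfrac12\nabla_i^2+V(\mathbf r_i)\Big)+g\sum_{i<j}v(\mathbf r_i-\mathbf r_j),\qquad V=\tfrac12\omega^2\sum_{\alpha=1}^3K_\alpha r_\alpha^2 .\tag{2}$$
We assume $v=w*w$, where $w$ is a radial Schwartz function of unit integral. Both $w$ and its Fourier transform $\hat w$ are to be positive, and each of their derivatives is to be bounded by a multiple of the function itself. An example is $w\propto\exp(-\sqrt{1+r^2})$. The limit we study is
$$g\to0,\qquad \omega\to0,\qquad \omega^2|\ln\omega|/g\to0,\qquad \mathcal N=g\omega^3N\ \text{ fixed}.\tag{3}$$

Let $\nu=(\mu-V)_+$, with $\mu$ fixed by $\int\nu=gN$. Then $\nu/g$ is the Thomas-Fermi density, and $\mu$ depends only on $\mathcal N$ and $K$. The healing length is of order $\mu^{-1/2}$. Since $a\simeq g/4\pi$, we have $\sqrt{a^3n(0)}\simeq g\sqrt\mu/(8\pi^{3/2})$, so the effect we seek is of order $g$. The third condition in (3) says that it dominates the finite-size shift estimated in [2].

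Let $\Psi>0$ be the exact ground state, and let $E_n$ be the exact levels. A modulation of the trap couples to $Q_\alpha=\frac12\sum_ir_{i\alpha}^2$. The linear response is described by the matrix of strength functions
$$S_{\alpha\beta}(\Omega)=\sum_{n>0}\frac{(E_n-E_0)\langle0|Q_\alpha|n\rangle\langle n|Q_\beta|0\rangle}{\sqrt{\langle Q_\alpha\rangle\langle Q_\beta\rangle}}\;\delta\Big(\Omega-\frac{E_n-E_0}{\omega}\Big).\tag{4}$$
By the $f$-sum rule, $\int S\,d\Omega$ is the unit matrix.

We first determine the energy and the local correlations of $\Psi$. We then deform $\Psi$ to obtain lower bounds on two moments of $S$. Finally we show that one of these bounds is saturated on average, which fixes $S$. Bounds by sum rules are an old tool [15], and the deformation includes a backflow in the sense of Feynman and Cohen [16].

It is convenient to measure extensive quantities in units of the volume $\omega^{-3}$. We write $\langle\!\langle\cdot\rangle\!\rangle=\omega^3\langle\cdot\rangle$ and
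$$\overline{F}=\omega^3\!\int\! F(\nu)\,d^3r,\qquad \mathrm{Tr}\,q=\omega^3\!\int\!\frac{d^3r\,d^3k}{(2\pi)^3}\,q .$$
For fields $p(\mathbf r)$ and vectors $y\in\mathbb R^{3N}$ that depend on the particle positions, we set $\|p\|^2=\langle\!\langle\int p^2\rangle\!\rangle$ and $\|y\|^2=\langle\!\langle|y|^2\rangle\!\rangle$. The corresponding scalar products are $(\cdot,\cdot)$, and $\approx$ means that the difference tends to zero in norm. We also need
$$e=\frac{k^2}2,\quad G=k^2\nu\hat v,\quad \epsilon=\sqrt{e^2+G},\quad j=\frac1{\epsilon+e},\quad c=\frac G{2\epsilon},\quad \beta(\nu)=\int\!\frac{d^3k}{(2\pi)^3}\frac{\epsilon-e}2 .\tag{5}$$
These satisfy $Gj=\epsilon-e$ and $k^2j+Gj^2=1$.

By a *symbol* we mean a smooth real function $q(\omega\mathbf r,\mathbf k)$, even in $\mathbf k$, with compact support in $\{\nu>0,\ \mathbf k\ne0\}$. We use the standard properties of its Weyl operator $\mathrm{Op}(q)$ [17]:

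- Its kernel decays rapidly in $\mathbf r-\mathbf r'$, uniformly in $\omega$, and its trace is $\omega^{-3}\mathrm{Tr}\,q$.
- Products with other such operators, with $\nu$, or with derivatives and convolutions correspond to products of symbols, up to $O(\omega)$.
- If $q\ge0$, then $\mathrm{Op}(q)\ge-O(\omega)$. The same holds for a constant plus a symbol.

Estimates will be uniform for $K$ in compact subsets of $\{K_\alpha>0\}$. It suffices to prove them along a subsequence of an arbitrary sequence obeying (3). We may therefore assume that $K$ converges, and choose symbols for the limiting trap.

The fluctuations of the density are described by
$$\rho=g\sum_i\delta(\mathbf r-\mathbf r_i),\qquad \sigma=\rho-\nu,\qquad \psi=g^{-1/2}w*\sigma,\qquad \tilde\rho=w*\rho=w*\nu+\sqrt g\,\psi .$$
For an even Schwartz function $h$ with $\hat h/\hat v$ polynomially bounded, substitution of $\rho=\nu+\sigma$ gives
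$$\Big\langle\!\!\Big\langle\frac g2\sum_{i,j}h(\mathbf r_i-\mathbf r_j)\Big\rangle\!\!\Big\rangle=\hat h(0)\,\Pi+\frac12\Big(\psi,\frac{\hat h}{\hat v}\psi\Big)+o(1)(1+\|\psi\|),\tag{6}$$
where $\Pi=\langle\!\langle\sum_i\nu(\mathbf r_i)\rangle\!\rangle-\overline{\nu^2}/2g$.

To check the remainder, note that $|h*\nu-\hat h(0)\nu|\le Cd$ with $d=\omega^2 1_{\nu>0}+\omega(1+\mathrm{dist})^{-4}$, where dist is the distance to the surface of the cloud. This function satisfies $d\le Cw*d$, $\int d\,(\nu+w*\nu)\le C/\omega$ and $\int d^2\le C$. The remainder is therefore at most $C\omega^2/g+C(\omega^3/g)^{1/2}\|\psi\|$.

Take $h=v$, and use $V+\nu=\mu+(V-\mu)_+$ and $\mu\mathcal N=\frac74\overline{\nu^2}$. In any state with mean particle number $N$,
$$\langle\!\langle H\rangle\!\rangle=\frac{5\overline{\nu^2}}{4g}-\frac{\mathcal Nv(0)}2+\langle\!\langle T\rangle\!\rangle+\tfrac12\|\psi\|^2+V_{\rm out}+o(1)(1+\|\psi\|).\tag{7}$$
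Here $T$ is the kinetic energy and $V_{\rm out}=\langle\!\langle\sum_i(V(\mathbf r_i)-\mu)_+\rangle\!\rangle$.

An upper bound on $E_0$ follows from the usual Bogoliubov state in Fock space. Take the condensate wave function $\nu/\sqrt{g(\nu+\omega)}$ and a squeezed vacuum whose two quadratures have covariances $\exp(\pm\mathrm{Op}(q))$. A factor $1+O(g+\omega)$ in the condensate makes the mean number equal to $N$. The condensate contributes $O(\omega^2|\ln\omega|/g)$ to $\langle\!\langle T\rangle\!\rangle$. By Wick's theorem, the part of $\psi$ that is not linear in the non-condensate operators has squared norm $O(g+\omega^2/g)$. Hence
$$\langle\!\langle T\rangle\!\rangle+\tfrac12\|\psi\|^2+V_{\rm out}=\tfrac12\mathrm{Tr}\big[e(\cosh q-1)+\nu\hat v\exp q\big]+o(1).$$
This tends to $\overline\beta$ as $\exp q$ approaches $e/\epsilon$.

The bound carries over to fixed $N$. Indeed, the ground state energy increases with the particle number, and below $N$ it increases by at most $C$ per particle, as one sees by adding a particle in an orbital of size $1/\omega$. Number fluctuations thus cost $O(\sqrt N)=o(\omega^{-3})$. With $\eta=\nabla\ln\Psi$, we conclude that the exact ground state satisfies
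$$\|\eta\|^2+\|\psi\|^2+2V_{\rm out}\le\mathrm{Tr}(Gj)+o(1).\tag{8}$$
From now on all averages refer to $\Psi$.

We need three consequences of (8). The first is that every spatial derivative of $\psi$ has bounded norm. Let $h$ be $w$ or one of its derivatives. The field $\Xi=g^{-1/2}\partial_\alpha h*\rho$ differs from the corresponding derivative of $\psi$ by $O(\omega/\sqrt g)$ in norm. Where $\tilde\rho>2\mu$, we have $|\Xi|\le Cg^{-1/2}\tilde\rho\le2C\psi$.

For the remaining region, take a smooth cutoff $\vartheta(\tilde\rho)$ equal to $1$ below $2\mu$ and to $0$ above $4\mu$. At fixed $\mathbf r$, $\Xi$ is the divergence in $\mathbb R^{3N}$ of the vector with components $y_{i\alpha}=-\sqrt g\,h(\mathbf r-\mathbf r_i)$. Integration by parts and the Schwarz inequality give
$$\langle\vartheta^2\Xi^2\rangle=-\langle y\cdot\nabla(\vartheta^2\Xi)\rangle-2\langle\vartheta^2\Xi\,y\cdot\eta\rangle\le C\langle\tilde\rho\rangle+\tfrac12\langle\vartheta^2\Xi^2\rangle+C\Big\langle\sum_iw(\mathbf r-\mathbf r_i)|\eta_i|^2\Big\rangle .$$
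Integrating over $\mathbf r$ proves the claim.

The second consequence allows sums over particles to be replaced by integrals. Let $\sigma^*(\mathbf r)$ be the supremum of $|\int F\sigma|$ over functions $F$ of unit $C^1$ norm supported in the unit ball $B_{\mathbf r}$ about $\mathbf r$. Then
$$\|\sigma^*\|\to0,\qquad \Big|\int F\sigma\Big|\le C\int\sigma^*(\mathbf r)\,|F|_{C^1(B_{\mathbf r})}\,d^3r .\tag{9}$$
The inequality follows from a partition of unity. For the limit, smooth the test function with a kernel of width $\delta$ whose Fourier transform has compact support. The smoothing error contributes at most $C\delta\|w*(\rho+\nu)\|\le C\delta$. The smoothed part contributes at most $C_\delta\sqrt g\|\psi\|$, because $\hat w>0$. Now let $g\to0$ and then $\delta\to0$.

The third consequence isolates rare large fluctuations, as in Chacon's biting lemma [18]. Call a field of bounded norm *tame* if, for every $\delta>0$, it is eventually the sum of a uniformly bounded field and a field of norm below $\delta$. Integrable convolutions and the operators $\mathrm{Op}(q)$ preserve tameness.

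Let $\tau_0$ be smooth and odd, with $0\le\tau_0'\le1$, equal to $x$ on $[-1,1]$ and constant for $x\ge2$. Put $\tau(x)=\Lambda\tau_0(x/\Lambda)$ and $\psi_\Lambda=\tau(\psi)$. Along a subsequence, $\mathcal I(l)=\lim\langle\!\langle\int\min(\psi^2,l^2)\rangle\!\rangle$ exists for all integers $l$, and it increases to a finite limit $\mathcal I(\infty)$. Let $\Lambda\to\infty$ so slowly that $\langle\!\langle\int\min(\psi^2,4\Lambda^2)\rangle\!\rangle\to\mathcal I(\infty)$, and that every power of $\Lambda$ times $\|\sigma^*\|+\sqrt g+\omega/\sqrt g$ tends to zero. Then
$$\limsup\Big\langle\!\!\Big\langle\int(\psi_\Lambda^2-l^2)_+\Big\rangle\!\!\Big\rangle\le\mathcal I(\infty)-\mathcal I(l),$$
so $\psi_\Lambda$ is tame. The indicator $1_>$ of $\{|\psi|>\Lambda\}$ has norm at most $C/\Lambda$. Hence $1_>p\approx0$ for every tame $p$.

We can now construct the backflow. Define a map $R$ from fields to vectors by
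$$(Rp)_i=\sqrt g\,(\nabla w*p)(\mathbf r_i),\qquad [q]\equiv R\,\mathrm{Op}(q)\psi_\Lambda .$$
The adjoint $R^*y$ is the derivative of $\psi$ along $y$. We control $R$ on two classes of fields.

On fields supported in $\{|\psi|\le2\Lambda\}$, $R$ is bounded. This is because $\tilde\rho\le C$ there and $|R^*y|^2\le C\tilde\rho\sum_iw(\mathbf r-\mathbf r_i)|y_i|^2$.

On fields with $|p|\le C\Lambda$, we use the identity $R^*MRp=-\nabla w*(\rho M\nabla w*p)$, where $M$ is a diagonal $3\times3$ matrix acting on each particle. By (9), replacing $\rho$ by $\nu$ changes the right side by at most $C\Lambda\,w*\sigma^*\approx0$. Therefore
$$R^*M[q]\approx\mathrm{Op}(G\ell_1q)\psi_\Lambda,\qquad \ell_n=\mathbf k\cdot M^n\mathbf k/k^2.\tag{10}$$

In both classes $p\approx0$ implies $Rp\approx0$. If $p$ is in the first class and $p\approx\mathrm{Op}(q)\psi_\Lambda$, splitting the difference at $|\psi|=2\Lambda$ shows that $Rp\approx[q]$. The same arguments apply when $w$ is replaced by one of its derivatives in the definition of $R$.

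For a symbol $b$, put $B=\mathrm{Op}(b)$ and $Z=\frac12\int\psi_\Lambda B\psi_\Lambda$. The backflow is $u=\nabla Z$. Write $p=\tau'(\psi)B\psi_\Lambda$ and $\zeta=w*p$. Differentiation gives
$$u=Rp\approx[b],\qquad \nabla\nabla Z=D+L,\qquad L=R\mathcal BR^*,\qquad \mathcal B=\tau'B\tau'+\tau''\,(B\psi_\Lambda).\tag{11}$$
The matrix $D$ is block diagonal, with blocks $D_i=\sqrt g\,\nabla\nabla\zeta(\mathbf r_i)=O(\sqrt g\Lambda)$. The operator $\mathcal B$ is bounded and supported in $\{|\psi|\le2\Lambda\}$, and on tame fields it acts asymptotically as $B$. Thus $L$ is bounded and $L[q]\approx[Gbq]$. We claim that
$$\langle\!\langle\nabla^2Z\rangle\!\rangle=\mathrm{Tr}(Gb)-(\psi_\Lambda,\mathrm{Op}(k^2b)\psi_\Lambda)+o(1),\tag{12}$$
$$\nabla\,\mathrm{tr}(ML)\approx\nabla\,\mathrm{tr}(DL)\approx\nabla\,\mathrm{tr}\,L^2\approx0 .\tag{13}$$

For (12), we have $\mathrm{tr}D=\int p\,(\nabla^2\psi+g^{-1/2}\nabla^2w*\nu)$, whose last part is negligible. Since $\|\nabla^2\psi\|\le C$, we may replace $p$ by $B\psi_\Lambda$ and integrate by parts. The field $\nabla^2B\psi_\Lambda$ is tame, so $\psi$ can then be replaced by $\psi_\Lambda$. This gives the second term.

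Next, $\mathrm{tr}L=\int\rho F$, where $F(\mathbf r)$ is the quadratic form of $\mathcal B$ on $\nabla w(\mathbf r-\cdot)$. Replacing $\mathcal B$ by $B$ costs at most $C\|\tilde\rho\|\|1_>\|\to0$. Replacing $\rho$ by $\nu$, as (9) allows, then gives the first term.

For (13), each trace depends on $\mathbf r_i$ explicitly and through $\psi$. The explicit derivative is $O(g)$ for each particle, so its squared norm is $O(g^2N\omega^3)=O(g)$. The derivative through $\psi$ has the form $Rp'$, with $p'$ supported in $\{|\psi|\le2\Lambda\}$. On that set the kernels of $R^*MR$, $R^*DR$ and $R^*LR$ are bounded, because $\tilde\rho\le C$. Every term in the variation of $\mathcal B$ contains $\tau''$ or $\tau'''B\psi_\Lambda$, both bounded by $C1_>$, and so contributes at most $C\|1_>\|$ to $\|p'\|$. The variation of $D$ in $\mathrm{tr}(DL)$ contributes at most $C\sqrt g\|\tilde\rho\|$. Hence $p'\approx0$, which proves (13).

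The structure of the ground state now follows by completing a square. Take $b=\theta j$, where $\theta$ is a symbol with $0\le\theta\le1$. Integration by parts gives $2(\eta,u)=-\langle\!\langle\nabla^2Z\rangle\!\rangle$. Also $(\psi-\psi_\Lambda,\psi_\Lambda)\to0$, by tameness. Using (10) and (12), we find
$$\|\eta\|^2+\|\psi\|^2=\|\eta+[b]\|^2+\|\psi-\psi_\Lambda\|^2+\mathrm{Tr}(Gb)+\big(\psi_\Lambda,(1-\mathrm{Op}(k^2b+Gb^2))\psi_\Lambda\big)+o(1).$$
Since $k^2b+Gb^2\le\theta$ and $(1-\theta)^2\le1-\theta$, comparison with (8) yields
$$\|\eta+[\theta j]\|^2+\|\psi-\psi_\Lambda\|^2+\|(1-\mathrm{Op}(\theta))\psi_\Lambda\|^2+2V_{\rm out}\le\mathrm{Tr}[(1-\theta)Gj]+o(1).\tag{14}$$
The trace on the right vanishes as $\theta$ increases to $1$. Therefore $V_{\rm out}\to0$, and $\psi\approx\psi_\Lambda$ is tame. The derivatives of $\psi$ are tame too: their low-momentum parts are convolutions of $\psi$, and their high-momentum parts are small by the bound on the next derivative. Moreover (8) is saturated, so that
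$$\omega^3E_0=\mathcal E(K)+o(1),\qquad \mathcal E=\frac{5\overline{\nu^2}}{4g}+\overline\beta-\frac{\mathcal Nv(0)}2 .\tag{15}$$

Equation (14) says that $\Psi$ has nearly the logarithmic gradient of the Bogoliubov-Zubarev wave function [19]. In scalar products with vectors of bounded norm we may replace $\eta$ by $-[\theta j]$, and let $\theta\to1$ after the limit (3). We abbreviate this by $\eta\to-[j]$.

Apply this rule to $2(\eta,u)=-\langle\!\langle\nabla^2Z\rangle\!\rangle$ with an arbitrary symbol $b$. Since $k^2+2Gj=2\epsilon$, we get $(\psi,\mathrm{Op}(2\epsilon b)\psi)\to\mathrm{Tr}(Gb)$. Together with (10), this means
$$(\psi,\mathrm{Op}(q)\psi)\to\mathrm{Tr}(cq),\qquad ([q],M^n[q'])\to\mathrm{Tr}(cG\ell_nqq').\tag{16}$$
The first relation extends to smooth $q(\mathbf k)$ of polynomial growth, by the third term of (14) and the bounds on the derivatives of $\psi$.

We now displace the particles according to
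$$\mathbf r_i\to\mathbf r_i+sU_i,\qquad U_i=M\mathbf r_i+u_i,\qquad J=\nabla U=M+D+L,\tag{17}$$
with $M$ diagonal and bounded. For small $s$ this is a diffeomorphism. Transporting $\Psi$ with the square root of the Jacobian gives a normalized symmetric state $\Psi-sA\Psi+O(s^2)$, where $A=U\cdot\nabla+\frac12\nabla\cdot U$. With $\mathcal H=H-E_0$, the coefficient of $s^2$ in its energy, multiplied by $\omega^3$, is
$$\mathcal E_2=\omega^3\langle A\Psi|\mathcal H|A\Psi\rangle .$$
We evaluate it term by term, writing $t_n=\mathrm{tr}M^n$ for the $3\times3$ traces.

The kinetic energy of the deformed state is exactly $\frac12\langle|(1+sJ)^{-1}(\eta-\frac12\nabla\ln\det(1+sJ))|^2\rangle$. It contributes to $\mathcal E_2$ the amount
$$\tfrac12\|y\|^2+(J\eta,y)+\tfrac14(\eta,\nabla\mathrm{tr}J^2),\qquad y=J\eta+\tfrac12\nabla\mathrm{tr}J .$$
By (13), only the traces built from $M$ and $D$ matter. With $\nabla_M^2=\sum_\alpha M_\alpha\partial_\alpha^2$, their gradients are
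$$\nabla_i\mathrm{tr}(MD)=\sqrt g\,\nabla\nabla_M^2\zeta(\mathbf r_i)+\big(R\mathcal B\,\nabla_M^2(\psi+g^{-1/2}w*\nu)\big)_i,$$
$$\nabla_i\mathrm{tr}D^2=g\nabla|\nabla\nabla\zeta|^2(\mathbf r_i)+2\sum_{\alpha\beta}\big(R\mathcal B\,[\partial_\alpha\partial_\beta w*(\rho\,\partial_\alpha\partial_\beta\zeta)]\big)_i .$$
Using (9) and the tameness of $\nabla_M^2\psi$, we get $\nabla\mathrm{tr}(MD)\approx-2[k^2\ell_1b]$ and $\nabla\mathrm{tr}D^2\approx2[k^2Gb^2]$. Hence
$$J\eta\to-M[j]-[Gjb],\qquad y\to-M[j]-[b/j],\qquad \nabla\mathrm{tr}J^2\approx[2k^2Gb^2-4k^2\ell_1b].$$
By (16), the kinetic contribution tends to
$$\mathrm{Tr}\Big\{cG\Big[\tfrac32j^2\ell_2+3\ell_1b+\tfrac12(3\epsilon^2+e^2)b^2\Big]\Big\}.\tag{18}$$

The trap contributes $\sum_\alpha M_\alpha^2V_\alpha+O(\omega/\sqrt g)$, where $V_\alpha=\omega^2K_\alpha\langle\!\langle Q_\alpha\rangle\!\rangle=O(1/g)$.

The interaction contributes the average of $\frac g4\sum_{i,j}(U_i-U_j)\cdot\nabla\nabla v(\mathbf r_i-\mathbf r_j)\,(U_i-U_j)$. Let $v_n$ be the $n$th derivative of $v((1+sM)\mathbf r)$ at $s=0$, so that $\hat v_1(0)=-t_1$ and $\hat v_2(0)=t_1^2+t_2$. There are three parts.

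- The part without $u$ is given by (6) with $h=v_2/2$.
- In the part linear in $u$ we use $\nabla\nabla v\,M\mathbf r=\nabla v_1-M\nabla v$. It equals $(R^*u,(\hat v_1/\hat v)\psi)-(R^*Mu,\psi)+O(\omega/\sqrt g)$.
- The quadratic part is $\frac12\|R^*u\|^2+\frac12\langle\!\langle\sum_iu_i\cdot(\nabla\nabla v*\rho)(\mathbf r_i)\,u_i\rangle\!\rangle$. Its last term is at most $C\Lambda^2(\omega+\sqrt g\|\tilde\rho\|\|\psi\|)\to0$.

Up to $o(1)$, their sum is
$$\tfrac12(t_1^2+t_2)\Pi+\mathrm{Tr}\Big\{\frac{c\hat v_2}{4\hat v}+cGb\Big(\frac{\hat v_1}{\hat v}-\ell_1\Big)+\tfrac12cG^2b^2\Big\}.\tag{19}$$

The terms of (18) and (19) that contain $b$ add up to $\mathrm{Tr}\{cG(\kappa b+2\epsilon^2b^2)\}$, with $\kappa=2\ell_1+\hat v_1/\hat v$. We choose $b=-\theta\kappa/4\epsilon^2$ and again let $\theta\to1$ at the end. The traces in (18) and (19) then combine into
$$\mathrm{Tr}\Big\{\tfrac32cGj^2\ell_2+\frac{c\hat v_2}{4\hat v}-\frac{G^2\kappa^2}{16\epsilon^3}\Big\}.\tag{20}$$
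The last term is the gain from the backflow. It is of the same order as the effect we want, so a pure scaling of $\Psi$ would give the wrong shift.

Expression (20) has a thermodynamic meaning. The function $\Phi=(\epsilon-e)/2$ is homogeneous of degree one in $e$ and $x=\nu\hat v$, and
$$e\Phi_e=cGj^2/2,\qquad x\Phi_x=c/2,\qquad x^2\Phi_{xx}=-G^2/8\epsilon^3 .$$
Replace $e$ by $\frac12|(1+sM)^{-1}\mathbf k|^2$, and $\hat v$ by the transform of $v((1+sM)\mathbf r)$. Then (20) is the coefficient of $s^2$ in $\mathrm{Tr}\,\Phi$. On the other hand, a change of the variable $\mathbf k$ gives $\mathrm{Tr}\,\Phi=\overline{\Delta\,\beta(\nu/\Delta)}$, with $\Delta=\det(1+sM)$. Setting $P_1=\overline{\nu\beta'-\beta}$, the coefficient of $s$ is $-t_1P_1$, and (20) equals
$$\tfrac12t_1^2\,\overline{\nu^2\beta''}-\tfrac12(t_1^2-t_2)P_1 .$$

It remains to find $V_\alpha$ and $\Pi$. The energy is stationary at $s=0$. For $b=0$, by (6) and (16), this virial identity reads $2\sum_\alpha M_\alpha V_\alpha=t_1(\Pi+P_1)+o(1)$. Since $V_{\rm out}\to0$, we also have $\Pi+\sum_\alpha V_\alpha=5\overline{\nu^2}/4g+o(1)$. Therefore
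$$2V_\alpha=P+o(1),\qquad \Pi+P_1=P+o(1),\qquad P=\frac{\overline{\nu^2}}{2g}+\frac25P_1 .\tag{21}$$
Collecting all contributions, we obtain
$$\mathcal E_2=\frac P2\Big[2t_2+(1+g\Gamma)t_1^2\Big]+o(1),\qquad \Gamma=\frac{2\overline I}{\overline{\nu^2}},\qquad I=\nu^2\beta''-2\nu\beta'+2\beta .\tag{22}$$

We use this result to bound the moments $\chi(z)=\int S\,d\Omega/(\Omega^2+z)$ for $z=0$ and $z=1$. For any function $F$ of the positions, $-2\langle A\Psi|F\Psi\rangle=\langle U\cdot\nabla F\rangle$ and $\langle F\Psi|\mathcal H|F\Psi\rangle=\frac12\langle|\nabla F|^2\rangle$. Consequently
$$\langle A\Psi|\mathcal H^{-1}|A\Psi\rangle=\sup_F\big\langle U\cdot\nabla F-\tfrac12|\nabla F|^2\big\rangle\le\tfrac12\langle|U|^2\rangle .$$
Take $-A\Psi$ as a trial vector for the inverse of $\mathcal H+z\omega^2\mathcal H^{-1}$, on the complement of $\Psi$. For an observable $Q$ with $\langle Q\rangle=0$ this gives
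$$\Big\langle\!\!\Big\langle Q\frac{\mathcal H}{\mathcal H^2+z\omega^2}Q\Big\rangle\!\!\Big\rangle\ge\langle\!\langle U\cdot\nabla Q\rangle\!\rangle-\mathcal E_2-\tfrac12z\omega^2\|U\|^2 .\tag{23}$$

Choose $Q=\omega^2\sum_\alpha\xi_\alpha(K_\alpha P/2V_\alpha)^{1/2}(Q_\alpha-\langle Q_\alpha\rangle)$ and $M_\alpha=\sqrt{K_\alpha}\,\xi'_\alpha$. The backflow changes the first and last terms on the right only by $O(\omega/\sqrt g)$. Dividing by $P/2$, which is of order $1/g$, we get
$$\xi\cdot\chi(z)\xi\ge2\xi\cdot\xi'-\xi'\cdot(W+z)\xi'-o(g),$$
where
$$W_{\alpha\beta}=\sqrt{K_\alpha K_\beta}\,\big(2\delta_{\alpha\beta}+1+g\Gamma\big).\tag{24}$$
The best choice of $\xi'$ yields the matrix inequalities
$$\chi(z)\ge(W+z)^{-1}-o(g),\qquad z=0,1,\tag{25}$$
which hold for every trap.

The moment $\chi(0)$ is also the static polarizability. Since $E_0$ is a simple eigenvalue, it obeys the exact relation
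$$-\omega^3\frac{\partial^2E_0}{\partial K_\alpha\partial K_\beta}=2\sqrt{\frac{V_\alpha V_\beta}{K_\alpha K_\beta}}\;\chi_{\alpha\beta}(0).\tag{26}$$
We compare this with the derivatives of $\mathcal E$. At fixed $\mathcal N$ we have $\mu\propto(K_1K_2K_3)^{1/5}$, and the volume of the cloud is proportional to $1/\mu$. Thus $2K_\alpha\partial/\partial K_\alpha$ acts under the bar as $\frac25(\nu\partial_\nu-1)$. It takes $\mathcal E$ to $P$, and $P$ to $\frac25P+\frac4{25}\overline I$. Inverting (24), one finds
$$-\frac{\partial^2\mathcal E}{\partial K_\alpha\partial K_\beta}=\frac{2P\delta_{\alpha\beta}-\frac25P-\frac4{25}\overline I}{4K_\alpha K_\beta}=\frac{P\,(W^{-1})_{\alpha\beta}}{\sqrt{K_\alpha K_\beta}}+O(g).\tag{27}$$

The remainder in (15) cannot be differentiated, and this is where an average over traps enters. By (21) and (25)–(27), the Hessian $X$ of $\mathcal E-\omega^3E_0$ satisfies $X\ge-o(1)$. For a smooth weight $\phi(K)\ge0$ of compact support, (15) gives
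$$\int\phi\;\mathrm{tr}X\,dK=\int(\nabla_K^2\phi)\,(\mathcal E-\omega^3E_0)\,dK=o(1).$$
Hence $X\to0$ locally in $L^1$. There is therefore a function $\delta(K)\ge0$, of order $o(g)$ locally in $L^1$, such that
$$|\chi(0)-W^{-1}|\le\delta,\qquad \chi(1)\ge(W+1)^{-1}-\delta .$$
The same argument works within the spherical traps $K_1=K_2=K_3$, or the axial traps $K_1=K_2$. One restricts all matrices to the corresponding subspace of $\mathbb R^3$, which they preserve by symmetry.

These two inequalities determine $S$. Put $Y=1/(1+\Omega^2)$. Work in an orthonormal eigenbasis of $W$, with eigenvalues $\Omega_n^2$ and corresponding values $Y_n$. The function $\Omega^{-2}=Y/(1-Y)$ has second derivative at least $2$, so
$$\frac1{(1-Y_n)^2}\int(Y-Y_n)S_{nn}\,d\Omega+\int(Y-Y_n)^2S_{nn}\,d\Omega\le\delta .$$
The first integral is at least $-\delta$, so both integrals are $O(\delta)$. The nonnegative matrix $\chi(1)-(W+1)^{-1}+\delta$ then has diagonal elements $O(\delta)$, and hence all its elements are $O(\delta)$.

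Now let $\varphi$ be any bounded $C^2$ function on $(0,\infty)$. It is the sum of its linear interpolation in $Y$ at $Y_n$ and $Y_{n'}$ (the tangent, if they coincide) and of $(Y-Y_n)(Y-Y_{n'})$ times a bounded function. The integral of the first piece against $S_{nn'}$ is fixed by the $f$-sum rule and $\chi(1)$. That of the second is $O(\delta)$, by the Schwarz inequality. We have proved the main result: in the limit (3),
$$\boxed{\ \frac1g\int_{\mathcal C}dK\,\Big|\int\varphi(\Omega)\,S(\Omega)\,d\Omega-\varphi\big(\sqrt W\big)\Big|\to0\ }\tag{28}$$
for every such $\varphi$ and every compact set $\mathcal C$ of spherical, axial or triaxial traps. Here $dK$ is Lebesgue measure on the chosen family, and the matrices are restricted as above.

The absolute value in (28) is inside the average. The exact response thus agrees, to $o(g)$, with that of undamped modes of frequencies $\omega\Omega_n$, except on a set of traps whose measure tends to zero. The choice $\varphi=\sin(\Omega\,\omega t)/\Omega$, at fixed $\omega t$, gives the oscillation of the cloud after a weak kick. Smooth windows in $\Omega$ give the weight and the centroid of each line.

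For a spherical trap, $\Omega^2=K_1(5+3g\Gamma)$. Outside the exceptional set, the centroid of the breathing line is therefore shifted by
$$\frac{\delta\omega_M}{\omega_M}=\frac3{10}\,g\,\Gamma+o(g).\tag{29}$$
To evaluate $\Gamma$, note that $\partial_x(x^2\Phi_{xx}-2x\Phi_x+2\Phi)=x^2\Phi_{xxx}$. Equation (22) then becomes
$$\Gamma=\frac{105}{4\mu^2}\int_0^1I\big(\mu(1-r^2)\big)\,r^2dr,\qquad I(\nu)=\frac32\int\!\frac{d^3k}{(2\pi)^3}\int_0^{\nu\hat v(k)}\!\frac{e^3x^2\,dx}{(e^2+2ex)^{5/2}} .\tag{30}$$
The shift is thus positive for any ratio of the range to the healing length.

If $\hat v$ is replaced by $1$, the integrals give $I=2\nu^{5/2}/5\pi^2$ and $\Gamma=\Gamma_0=105\sqrt\mu/512\pi$. With this value, (29) is exactly (1). For the actual potential $0<\hat v\le1$, and the integrand in (30) is at most $x^2/e^2$. Integrating this bound from $\nu\hat v$ to $\nu$ gives
$$1-\frac{2048}{315\pi}\,r_0\sqrt\mu\le\frac{\Gamma}{\Gamma_0}\le1,\qquad r_0=\int_0^\infty\frac{1-\hat v(k)^3}{k^2}\,dk .\tag{31}$$
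Hence (1) is an upper bound to the first-order shift for all potentials of our class. It becomes exact when the healing length is large compared with $r_0$, that is, when $\mu\to0$ after the limit (3).

The scope of the result should be kept in mind. The gas parameter $a^3n(0)$ tends to zero, but many particles lie within the range of the force, as in [10]. Hard cores, and forces of range comparable to $a$, are not covered. We have not excluded an exceptional set of traps, on which only (25) is known. Finally, (28) fixes the centroid of a line to $o(g)$ but bounds its width only by $o(\sqrt g)$. It locates an individual eigenvalue to $o(g)$ only if a single level carries the line.

For a deformed trap, the eigenvalues of (24) that depend on $\Gamma$ solve $\sum_\alpha K_\alpha/(\Omega^2-2K_\alpha)=1/(1+g\Gamma)$. To first order in $g$,
$$\frac{\delta\Omega}{\Omega}=\frac{g\Gamma}{2\Omega^2}\Big[\sum_\alpha\frac{K_\alpha}{(\Omega^2-2K_\alpha)^2}\Big]^{-1}.\tag{32}$$
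In a triaxial trap this applies to all three modes. In an axial trap with $K_3/K_1=\lambda^2$, it gives for the two $m=0$ modes
$$\frac{\delta\Omega_\pm}{\Omega_\pm}=\frac3{10}\,g\Gamma\left(\frac12\pm\frac{8+\lambda^2}{6\sqrt{9\lambda^4-16\lambda^2+16}}\right).\tag{33}$$
The bracket is the function $f_\pm(\lambda)$ of [2]. The dependence on the deformation is therefore the same for every range of the force.

To summarize, for soft repulsive potentials and on average over the trap frequencies, the first correction beyond mean field to these collective frequencies follows from the $N$-body Schrödinger equation. The only condition on the size of the cloud is that the finite-size shift be smaller than this correction. The extension to hard cores, and to every individual trap, is not settled here.

---

[1] S. Stringari, Phys. Rev. Lett. **77**, 2360 (1996).

[2] L. Pitaevskii and S. Stringari, Phys. Rev. Lett. **81**, 4541 (1998).

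[3] E. Braaten and J. Pearson, Phys. Rev. Lett. **82**, 255 (1999).

[4] A. Altmeyer et al., Phys. Rev. Lett. **98**, 040401 (2007).

[5] T.D. Lee, K. Huang, and C.N. Yang, Phys. Rev. **106**, 1135 (1957).

[6] G.E. Astrakharchik, cond-mat/0507711; I. Boettcher, S. Floerchinger, and C. Wetterich, arXiv:1103.5342.

[7] Y. Zhang and Z. Liang, arXiv:2408.09668.

[8] S. Giorgini, Phys. Rev. A **61**, 063615 (2000).

[9] J. Dereziński and L. Pettinari, arXiv:2610.27810.

[10] A. Giuliani and R. Seiringer, J. Stat. Phys. **135**, 915 (2009).

[11] H.-T. Yau and J. Yin, J. Stat. Phys. **136**, 453 (2009); S. Fournais and J.P. Solovej, Ann. Math. **192**, 893 (2020) and arXiv:2108.12022; G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, and B. Schlein, arXiv:2603.13084 and arXiv:2609.25314.

[12] P. Grech and R. Seiringer, Commun. Math. Phys. **322**, 559 (2013); L. Boßmann, S. Petrat, and R. Seiringer, Forum Math. Sigma **9**, e28 (2021).

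[13] P.T. Nam and A. Triay, arXiv:2106.11949; C. Brennecke, B. Schlein, and S. Schraven, arXiv:2108.11129.

[14] X. Chen, S. Shen, J. Wu, and Z. Zhang, arXiv:2112.14897; J. Chong, S. Shen, and Z. Zhang, arXiv:2409.14812.

[15] O. Bohigas, A.M. Lane, and J. Martorell, Phys. Rep. **51**, 267 (1979); F. Dalfovo and S. Stringari, cond-mat/9210021.

[16] R.P. Feynman and M. Cohen, Phys. Rev. **102**, 1189 (1956).

[17] M. Zworski, *Semiclassical Analysis* (American Mathematical Society, Providence, 2012), Chap. 4.

[18] J.K. Brooks and R.V. Chacon, Adv. Math. **37**, 16 (1980).

[19] N.N. Bogoliubov and D.N. Zubarev, Sov. Phys. JETP **1**, 83 (1955).
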